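# Ursell operators at arbitrary degeneracy: a convergent expansion beyond the generalized Beth Uhlenbeck formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** The generalized Beth Uhlenbeck formula gives the pressure of a degenerate gas to first order in the two body Ursell operator, with no control of the omitted terms. We rearrange the complete expansion into a series which converges in the thermodynamic limit for any repulsive potential of sufficiently short range $R$, hard cores included. For fermions the fugacity is arbitrary: at low temperature the only condition is $T\ge C\,T_F(k_FR)^{1/2}$. The pressure is analytic throughout this region. We also obtain it to second order in the scattering length, with a proven error $O(R^3)$. The same formula holds for bosons of fugacity smaller than one.

## 1. Introduction

The Beth Uhlenbeck formula [1] applies when both the interactions and the degeneracy of a gas are weak. Laloë [2] proposed to remove the second restriction by expanding in Ursell operators and summing exchange cycles of all lengths. Keeping one two body operator $U_2$, he obtained a generalized formula, which was developed further in [3, 4]. These articles do not bound the terms they omit. For fermions there is an additional difficulty, already noted in [2]: the sums over cycle lengths diverge when the fugacity $z=e^{\beta\mu}$ exceeds one. It is therefore natural to ask whether a degenerate gas with hard cores has a convergent expansion at all, and how accurate its first terms are.

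Other methods answer part of this question. Huang and Yang [5] and Lee and Yang [6] derived formal expansions to second order in the scattering length $a$. The convergent expansions of Ginibre [7] and of Poghosyan and Ueltschi [8] allow hard cores, but require $z<1$. For degenerate fermions, Seiringer [9] proved the first order correction to the pressure, and Lauritsen and Seiringer [10] proved the leading correction for a polarized gas. The second order has been established at zero temperature [11, 12], and by Chen, Wu and Zhang [12] for $T\lesssim T_F(k_Fa)^{1/2+\epsilon}$, in both cases without hard cores. For hard cores, the ground state bound of [13] stops just short of that order. Here $T_F$ and $k_F$ are the Fermi temperature and wave number.

In this article we construct an expansion which converges at any fugacity for fermions, provided that the potential is repulsive and its range is small enough. The precise statement is at the end of section 4. We then deduce the pressure to second order, with an error of third order; this is formula (30). To our knowledge, neither the convergence for hard core fermions with $z>1$, nor the second order formula at temperatures comparable to $T_F$, has been proved before.

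The method combines two bounds. The positivity of the potential controls collisions, and the Pauli principle controls long exchange cycles. An elementary subtraction, made in section 3, allows us to use both at once.

## 2. Ursell operators and time slices

We take $\hbar=2m=k_B=1$. The particles have $q$ internal states and move in a periodic cube of volume $\mathcal V=L^3$. We put $\eta=1$ for bosons and $\eta=-1$ for fermions. The hamiltonian is $-\sum_i\Delta_i+\sum_{i<j}v(x_i-x_j)$, and the pressure is $P=\lim(\beta\mathcal V)^{-1}\mathrm{Log}\,Z$, where $Z$ is the grand canonical partition function.

The potential $v$ is radial, measurable and independent of the internal states. It takes values in $[0,\infty]$ and vanishes for $|x|>R$. An unbounded potential is understood as the increasing limit of its bounded truncations. The scattering length is defined by:

$$\varphi(x)=1-\mathbb E_x\exp\Big(-\int_0^\infty v(X_t)\,dt\Big),\qquad \varphi(x)=\frac a{|x|}\quad(|x|>R),\tag{1}$$

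where $X_t$ is Brownian motion with generator $2\Delta$. Thus $a\le R$, with equality for hard spheres, and $a$ is the limit of the scattering lengths of the truncations.

We cut the interval $[0,\beta]$ into

$$M=\max\big(4,\lceil4\beta\mu\rceil\big)\tag{2}$$

slices, and choose the unit of length so that each slice has duration one. Then $\beta=M$ and $z=\zeta^M$, with $\zeta=e^\mu\le e^{1/4}$. Keeping $M$ fixed, we let $\zeta$ vary in a complex domain. For fermions it is:

$$\mathcal D=\{|\zeta|<\tfrac12\}\cup\{\zeta_0(1+u):\ 0<\zeta_0\le e^{1/4},\ |u|<c_0M^{-2}\},\tag{3}$$

where $c_0\le1/100$ is fixed in Appendix II. For bosons we fix $z_*<1$ and take $\mathcal D=\{|\zeta|^4<z_*\}$. The letters $C,c$ denote positive constants which depend only on $q$, and on $z_*$ for bosons. We always take $L$ large enough, depending on $M$.

A *segment* $\sigma$ consists of a slice $t\in\mathbb Z/M\mathbb Z$, an internal state, and a path $\omega$ of duration one. It begins at the point $\sigma^-=(t,\text{state},\omega(0))$ and ends at $\sigma^+=(t+1,\text{state},\omega(1))$. Its weight $\nu(d\sigma)$ is $\zeta$ times Lebesgue measure for $\omega(0)$ times Wiener measure with generator $\Delta$, with an extra factor $\eta$ in the last slice. Integrating over one segment gives the operator $A=\zeta e^\Delta\mathsf S$, where $\mathsf S$ shifts the slice and $\mathsf S^M=\eta$.

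Two segments are in *contact* if they belong to the same slice and come within distance $R$ at some common time. For such a pair we put:

$$\xi(\sigma,\sigma')=1-\exp\Big(-\int_0^1v(\omega(u)-\omega'(u))\,du\Big)\in[0,1],\tag{4}$$

and $\xi=0$ otherwise. The Feynman Kac formula gives, with $s=1$:

$$Z=\sum_N\frac1{N!}\sum_{\pi}\eta^{\mathrm{cyc}\,\pi}\int\prod_{i=1}^N\nu(d\sigma_i)\,\delta(\sigma_i^+,\sigma^-_{\pi(i)})\;B,\qquad B=\prod_{i<j}\big[1-s\,\xi(\sigma_i,\sigma_j)\big].\tag{5}$$

Here $\mathrm{cyc}\,\pi$ is the number of cycles of the permutation $\pi$. Indeed, $N_0$ particles correspond to $N_0$ segments in each slice, and the sum over $\pi$ inserts the symmetrizer or antisymmetrizer between consecutive slices. The last slice supplies the factor $\eta^{N_0}$ in the required sign $\eta^{N_0-\mathrm{cyc}\,\pi}$. We keep $s\in[0,1]$ as a parameter which counts the factors $\xi$.

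Expanding $B$ and collecting connected graphs within each slice gives the Ursell operators of [2], for the duration of one slice. The segments which carry no $\xi$ form either closed loops or lines joining these operators. Their sums are respectively:

$$\Xi_{ideal}=-\eta\,\mathrm{Tr\,Log}(1-A),\qquad \frac1{1-A}=1+G,\quad G=\frac A{1-A}.\tag{6}$$

If only one slice is used, the term linear in $\xi$ is the correction found in [2]:

$$z^2\,\mathrm{Tr}_{1,2}\Big\{U_2\,\frac{1+\eta P_{ex}}2\,(1+\eta f_1)(1+\eta f_2)\Big\},\qquad f_i=\frac1{e^{\beta(k_i^2-\mu)}-\eta}.\tag{7}$$

We cannot apply the usual determinant bounds to the lines in (6), because the term 1 is a delta function. The next section removes it.

## 3. Diagrams

The identities of this section are identities between formal power series in $\zeta$. Each order contains finitely many finite integrals, so all rearrangements are allowed.

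Put $\gamma=1/4$ for fermions, $\gamma=0$ for bosons, and $\theta=1-\gamma$. For a set $S$ of segments we define $W(S)$ by the first of the following relations. The second then follows from the binomial formula:

$$W(S)=\sum_{I\subset S}(-\gamma)^{|S\setminus I|}B(I),\qquad B(S)=\sum_{S'\subset S}\gamma^{|S\setminus S'|}\,W(S').\tag{8}$$

We insert the second relation into (5). The segments of $S'$ are called *active*. The others are called *passive*; they do not interact.

Let $\mathcal K$ be the random graph on $N$ segments in which each pair is joined independently with probability $s\xi$. Then $B(I)$ is the probability that $I$ contains no edge. Consequently $W$ is the average of $w(\mathcal K)=\sum_I(-\gamma)^{N-|I|}$, where $I$ runs over the sets containing no edge. We claim that, for every graph:

$$|w(\mathcal K)|\le\theta^N.\tag{9}$$

For bosons $w$ is 0 or 1. For fermions, choose a segment $\sigma$ with $d$ neighbours. According as $\sigma$ is outside or inside $I$, we get the usual recursion for independent sets:

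$$w(\mathcal K)=-\gamma\,w(\mathcal K\setminus\sigma)+(-\gamma)^d\,w(\mathcal K\setminus\{\sigma\text{ and its neighbours}\}).$$

If $d=0$, this equals $\theta\,w(\mathcal K\setminus\sigma)$. If $d\ge1$, induction bounds its modulus by $\theta^N(\gamma/\theta+\gamma^d/\theta^{d+1})\le\frac79\theta^N$. This proves (9).

Since $\frac34e^{1/4}<0.97$, there is a constant $\vartheta<1$ such that $\theta|\zeta|\le\vartheta$ on $\mathcal D$. Long runs of active segments are therefore suppressed, even when $z$ is large.

A maximal run of active segments along a cycle of $\pi$ is called a *chain*. It is *closed* if it fills the cycle, and *open* otherwise. We define connected parts with respect to the chains by:

$$W(c_1\cup\dots\cup c_p)=\sum_{\text{partitions of }\{1,\dots,p\}}\ \prod_{\text{blocks }b}W^c(c_i,\ i\in b).\tag{10}$$

Edges inside disjoint blocks are independent. Hence $W^c$ is the average of the quantity $w^c$ defined in the same way from $w$, at fixed $\mathcal K$.

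To bound $w^c$, call two chains, or two groups of chains, adjacent if an edge joins them. The function $w$ factorizes over the connected groups of chains. It can thus be written as a sum over partitions into connected groups $b$ of

$$\prod_b w(b)\prod_{b<b'}\big[1-\mathbf 1(b,b'\text{ adjacent})\big].$$

Expanding the last product in graphs and keeping the connected ones gives $w^c$. We now use Penrose's inequality [14]: for any graph, the sum of $(-1)^{\text{number of edges}}$ over its connected spanning subgraphs is bounded in modulus by its number of spanning trees.

Fix a spanning tree in each connected group, and an adjacent pair of chains for each pair of adjacent groups. A partition together with a tree on its groups is then encoded, injectively, by a spanning tree on the chains with some of its edges marked. With (9) we get $|w^c|\le2^{p-1}\theta^N\tau$. Here $N$ is the total length of the chains, and $\tau$ is the number of trees on the $p$ chains all of whose edges correspond to contacts.

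We put $\widetilde W=W^c$ for $p\ge2$, and $\widetilde W=W-\theta^N$ for $p=1$. The subtracted term, which is the value without interactions, is called a *bare chain*. If $E\le N^2$ is the number of pairs of segments in contact, then for $0\le j\le3$:

$$|\partial_s^j\widetilde W|\le C\,2^p\,\theta^NN^6\,\tau\;\mathbf 1\big(E\ge\max(1,j)\big).\tag{11}$$

Indeed, the average is affine in each edge probability. Its $j$-th derivative is therefore a sum, over ordered choices of $j$ distinct contacts, of $j$-fold differences of $w^c$ multiplied by factors $\xi\le1$. Moreover, $\widetilde W=0$ when $E=0$.

A *vertex* with $n$ open chains, going from points $X_i$ to points $Y_i$, is the kernel:

$$V_n(X,Y)=\sum_{m\ge0,\ n+m\ge1}\frac{\eta^m}{n!\,m!}\int\widetilde W(c_1,\dots,c_{n+m}).\tag{12}$$

The integral uses the weights $\nu$ and includes the sums over lengths. Each of the $m$ closed chains has the counting factor 1/length.

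The end of an open chain of a vertex is joined to the beginning of the next such chain by passive segments and bare chains. This sequence begins and ends with a passive segment, and each intermediate segment has total weight $\gamma+\theta=1$. Its sum is the *line*:

$$\Gamma=\gamma A+\gamma A\,\frac1{1-A}\,\gamma A=\gamma A+\gamma^2AG,\tag{13}$$

which contains no delta function. In the same way, the cycles which meet no vertex add up to $\Xi_{ideal}$. Since the logarithm selects connected diagrams:

$$\mathrm{Log}\,Z=\Xi_{ideal}+V_0+\sum_{r\ge1}\ \sum_{n_1,\dots,n_r\ge1}\Xi(n_1,\dots,n_r),\tag{14}$$

$$\Xi(n_1,\dots,n_r)=\frac1{r!}\int\prod_{i=1}^rV_{n_i}\sum_{\pi\ \mathrm{conn.}}\eta^{\mathrm{cyc}\,\pi}\prod_{l=1}^n\Gamma(Y_l,X_{\pi(l)}).\tag{15}$$

Here $n=\sum n_i$, and the sum is restricted to the permutations whose lines connect the $r$ vertices. For bosons $\Gamma=0$, and (14) is the loop expansion of [7].

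## 4. Two summations

The first summation is over the chains inside one vertex. We write $\langle\cdots\rangle$ for the integral over $p$ chains, open or closed, with $\zeta$ and the signs removed, divided by $M\mathcal V$. In infinite space, dividing by $\mathcal V$ means fixing one position. Appendix I shows that, for $R\le1$:

$$\langle\vartheta^NN^6\tau\rangle\le C^p\,p!\,R^{p-1}\qquad(p\ge2),\tag{16}$$

$$\langle\vartheta^NN^6\tau\,\mathbf 1(E\ge j)\rangle\le CR^j\qquad(1\le p\le j\le3).\tag{17}$$

Both hold in infinite space. In the box we need only (16), and (17) with $j=1$, which hold there too.

Let $\|V_n\|$ be the integral of $|V_n|$ over all its variables, divided by $M\mathcal V$. We combine (11), (16) and (17) with $1/(n!\,m!)\le2^p/p!$. For small $R$ the sum over $m$ is geometric, and:

$$\|\partial_s^jV_n\|\le C^{n+1}R^{\max(1,\,j,\,n-1)}.\tag{18}$$

This holds for $j\le3$ in infinite space, and for $j=0$ in the box.

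The second summation, needed only for fermions, is over the diagrams. Appendix II proves three properties of $G$ and $\Gamma$:

(a) On $\mathcal D$, their moduli integrated over one end point are at most $CM^2$.

(b) On $\mathcal D$, their kernels are scalar products $\langle\alpha_Y,\alpha'_X\rangle$ of Hilbert space vectors of norm at most $C$.

(c) For $0<\zeta\le e^{1/4}$, their spatial Fourier transforms between any two slices are bounded by $Ce^{-k^2}$.

We use the fermionic tree formula [15]:

$$\sum_{\pi\ \mathrm{conn.}}\mathrm{sgn}\,\pi\prod_l\Gamma(Y_l,X_{\pi(l)})=\sum_{\mathcal T}\pm\prod_{(Y,X)\in\mathcal T}\Gamma(Y,X)\int dm_{\mathcal T}\ \det\big[(u_{i(Y)}\cdot u_{i(X)})\,\Gamma(Y,X)\big].\tag{19}$$

In this formula $\mathcal T$ runs over the sets of $r-1$ lines, with distinct end points, which form a tree on the vertices. The measure $m_{\mathcal T}$ is a probability measure on families of unit vectors $u_1,\dots,u_r$. The determinant runs over the points not used by $\mathcal T$, and $i(\cdot)$ is the vertex containing a point.

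By (b) and Gram's inequality, the determinant is at most $C^n$. For $r\ge2$ there are $(r-2)!/\prod(d_i-1)!$ trees with degrees $d_i$, so the number of sets $\mathcal T$ is at most

$$(r-2)!\prod_i\sum_{d}d\binom{2n_i}d\le r!\,8^n.$$

We integrate from the leaves of the tree, using (a) and the invariance of $|V_n|$ under translations of space and of the slices. This gives:

$$(M\mathcal V)^{-1}|\Xi(n_1,\dots,n_r)|\le C^nM^{2(r-1)}\prod_i\|V_{n_i}\|.\tag{20}$$

We call $D=\sum_i\max(1,n_i-1)$ the *order* of a term. We have $r\le D$ and $n\le2D$, and at most $4^D$ sequences $(n_1,\dots,n_r)$ have order $D$. By (18), their total contribution is at most $C^DR^DM^{2D-2}$. The series (14), divided by $M\mathcal V$, therefore converges absolutely, uniformly in $\zeta\in\mathcal D$, $s$ and $L$, when $RM^2\le c$. In arbitrary units this condition reads:

$$R\le c\,\beta^{1/2}M^{-5/2}.\tag{21}$$

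It remains to identify the sum for $s=1$. Since $v\ge0$, comparison with the ideal gas shows that $Z$ is entire for fermions, and analytic in $|z|<1$ for bosons. The term $\Xi_{ideal}$ is analytic on $\mathcal D$, because $1-\eta(\zeta e^{-k^2})^M$ has a positive real part there. The exponential of the series and $Z$ have the same Taylor coefficients at $\zeta=0$. They therefore agree on the connected domain $\mathcal D$.

Each Taylor coefficient of (14) is a finite sum of integrals over connected families of segments. By the Gaussian decay of Wiener measure, its value per unit volume tends to the corresponding value in infinite space. Vitali's theorem then gives convergence on all of $\mathcal D$ to the series in infinite space. We have proved:

*Under condition (21), for fermions of any fugacity and for bosons with $z<z_*$, the expansion (14) converges and gives the exact pressure in the thermodynamic limit. The partition function has no zero in $\mathcal D$, and the pressure is an analytic function of the chemical potential on $(-\infty,\mu]$.*

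## 5. Dilute degenerate systems

From now on $\zeta$ is real and positive, space is infinite, and (21) holds.

### 5.1 Ideal gas; truncation of the series

Let $P(s)$ be the series (14) divided by $M\mathcal V$. Then $P(1)=P$, while $P(0)$ is the ideal gas pressure $P_0$. To truncate the Taylor expansion in $s$, we first establish a second bound on (15).

For a given permutation, choose a tree of lines, and Fourier transform the other $n-r+1$ lines. At fixed slices and internal states, the Fourier transform of a vertex is bounded by the integral of its modulus per unit volume. By (c), each tree line and each remaining momentum integral costs a constant. Summing over the discrete labels of a vertex gives $M\|V_{n_i}\|$. Hence:

$$(M\mathcal V)^{-1}|\Xi(n_1,\dots,n_r)|\le n!\,C^nM^{r-1}\prod_i\|V_{n_i}\|.\tag{22}$$

Both (20) and (22) apply to differentiated vertices. By Leibniz's rule and (18), the terms of order $D$ contribute to $|P'''(s)|$ at most

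$$C^DR^{\max(3,D)}\min\big(M^{2D-2},\ (2D)!\,M^{D-1}\big).$$

For $D\le2$ this is at most $CR^3M$. For $3\le D\le\sqrt M$, the second entry gives $C^DR^3M^2(2D)^6(4RM^2)^{D-3}$. For the remaining $D$, the first entry gives $C^DR^3D^8(RM^2)^{D-3}$. The term $V_0$ contributes $CR^3$. Decreasing $c$ in (21) if necessary, we get $|P'''(s)|\le CR^3M^2$ on $[0,1]$. The lower derivatives converge uniformly in the same way. Thus:

$$|P-P_0-P_1-P_2|\le CR^3M^2,\tag{23}$$

where $P_1$ and $P_2$ are the coefficients of $s$ and $s^2$.

### 5.2 Second order correction

We calculate $P_1$ and $P_2$ from the Ursell diagrams of section 2, whose lines are $1+G$. These diagrams are analytic on $\mathcal D$ and give the same power series in $\zeta$, so the two calculations agree. We may assume that $v$ is bounded. Our estimates do not involve its supremum, and both $a$ and the diagrams pass to the limit when the truncation is removed.

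The term $P_1$ contains one $U_2$. The term $P_2$ contains either two $U_2$'s, or one operator $U_3'$, the part of $U_3$ which is quadratic in $\xi$. The kernel of $U_3'$ is the path integral of $\xi_{12}\xi_{23}$ and of the two similar products.

The term 1 of a line can occur only when the line goes from an operator in one slice to an operator in the next. Since $M\ge4$, all the other lines of such a diagram are then of type $G$. If one line is replaced by 1, conservation expresses its momentum in terms of those of the $G$ lines. If two are, the diagram contains the product:

$$U_2^{(1)}U_2^{(1)}=U_2^{(2)}-U_2^{(1)}e^{-H_0}-e^{-H_0}U_2^{(1)},\tag{24}$$

where $H_0$ is the kinetic energy and $U_2^{(t)}=e^{-t(H_0+v)}-e^{-tH_0}$. We use the right side of (24) in that case. By (c), $P_1+P_2$ is then a sum of $O(M)$ integrals of matrix elements against weights which decay like Gaussians in *all* independent momenta.

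Let $Q=(\lambda+H_0)^{-1}$, and let $\mathsf T_{12}=v_{12}-v_{12}(\lambda+H_0+v_{12})^{-1}v_{12}$ be the collision operator. Along the contour formed by the rays $\lambda=1+ue^{\pm3\pi i/4}$, $u\ge0$, we have:

$$U_2^{(t)}=-\int\frac{d\lambda}{2\pi i}\,e^{\lambda t}\,Q\mathsf T_{12}Q,\qquad U_3'=\sum_{b\ne b'}\int\frac{d\lambda}{2\pi i}\,e^\lambda\,Q\mathsf T_bQ\mathsf T_{b'}Q-U_3'',\tag{25}$$

where $b,b'$ run over the three pairs of particles. The first relation is the resolvent identity. We now derive the second and bound $U_3''$.

Given three paths, take independent Poisson processes on $[0,1]$ with rates $v_{12}$ and $v_{23}$. The product $\xi_{12}\xi_{23}$ is the probability that both are nonempty. This event is the union of "some 12 point precedes some 23 point" and the reverse event. By locating the first 12 point and the last 23 point, we see that the former gives the operator

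$$\int_{0<t<t'<1}dt\,dt'\ e^{-t(H_0+v_{12})}\,v_{12}\,e^{-(t'-t)H_0}\,v_{23}\,e^{-(1-t')(H_0+v_{23})}.$$

Its Laplace transform in the total duration is $Q\mathsf T_{12}Q\mathsf T_{23}Q$. The intersection of the two events gives $U_3''$. It requires three points in the order $(12,23,12)$ or $(23,12,23)$. By Appendix I, such paths have measure at most $CR^3$ per unit volume. The lines which close $U_3''$ are bounded, so it contributes $O(R^3)$.

After removing the delta functions of the conserved momenta, the matrix elements of $\mathsf T_b$ are those of the relative motion, $\mathsf T(\lambda+\varepsilon;k',k)$. Here $\varepsilon\ge0$ is the energy of the center of mass and of the spectator, if any. Appendix III shows that, for $|\arg\lambda|\le3\pi/4$:

$$\Big|\mathsf T(\lambda;k',k)-g-\frac{g^2\kappa}{8\pi}\Big|\le CR^3(1+|\lambda|+k^2+k'^2)^3,\qquad g=8\pi a,\quad\kappa=\sqrt{\lambda/2}.\tag{26}$$

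The Gaussian weights and the factor $e^{\lambda t}$ absorb this polynomial. With an error $CMR^3$, we may therefore replace each $\mathsf T$ by $g+g^2\kappa/8\pi$ and keep only the terms of degree at most two in $g$.

To evaluate these terms, consider the bounded auxiliary interaction with relative momentum matrix elements $g_0\chi(k')\chi(k)$. Here $\chi$ is the indicator of $|k|<\Lambda$, and $g_0=g+g^2\int\chi(k)/2k^2$. All momentum integrals use the measure $d^3k/(2\pi)^3$. To second order in $g$, the collision matrix of this interaction is:

$$\chi(k')\chi(k)\Big[g+g^2\int\chi(k'')\Big(\frac1{2k''^2}-\frac1{2k''^2+\lambda}\Big)\Big].\tag{27}$$

The integral is bounded by $C|\lambda|^{1/2}$ and tends to $\kappa/8\pi$ as $\Lambda\to\infty$. By dominated convergence, the expression we want is the limit of the same diagrams for the auxiliary interaction, taken to second order in $g$.

For any bounded pair interaction, $U_l$ starts at order $l-1$, and the second order part of $U_3$ is the sum in (25) with $\mathsf T$ replaced by the interaction. Our diagrams thus contain exactly the first two orders of ordinary thermal perturbation theory. By Wick's theorem, these are:

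$$\begin{aligned}&-\frac{g_0}2\,q(q+\eta)\int\chi_{12}f_1f_2+\frac{g^2}2\,q(q+\eta)^2\int\partial_\mu f_1\Big(\int\chi_{12}f_2\Big)^2\\&+\frac{g^2}4\,q(q+\eta)\int\chi_{12}\chi_{34}\,\frac{f_1f_2(1+\eta f_3+\eta f_4)-f_3f_4(1+\eta f_1+\eta f_2)}{k_3^2+k_4^2-k_1^2-k_2^2},\end{aligned}\tag{28}$$

where $\chi_{ij}=\chi((k_i-k_j)/2)$ and $k_4=k_1+k_2-k_3$.

Taken as principal values, the two halves of the last integral are equal by symmetry. Their part without a third factor $f$ combines with the $g^2$ part of $g_0$. For $k=|k_1-k_2|/2<\Lambda$, this combination is proportional to

$$\mathrm{P.V.}\!\int\chi(k')\Big(\frac1{2(k'^2-k^2)}-\frac1{2k'^2}\Big)=\frac k{8\pi^2}\log\frac{\Lambda-k}{\Lambda+k}.$$

Its integral against $\chi_{12}f_1f_2$ tends to zero. In the remaining terms the factors $f$ provide Gaussian decay, and the cutoff can be removed. The denominator equals $2(k_3-k_1)\cdot(k_3-k_2)$. We therefore introduce:

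$$\rho=\int f_1,\qquad J=\mathrm{P.V.}\!\int\frac{f_1f_2f_3}{(k_3-k_1)\cdot(k_3-k_2)},\tag{29}$$

where the principal value is taken in the $k_3$ integral. The quantity $\rho$ is the ideal gas density per internal state. Using (23) and restoring the units, we obtain:

*Under condition (21), for fermions of any fugacity and for bosons with $z<z_*$:*

$$P=P_0-4\pi a\,q(q+\eta)\rho^2+32\pi^2a^2\,q(q+\eta)\Big[(q+\eta)\,\rho^2\,\frac{\partial\rho}{\partial\mu}+\eta J\Big]+\Delta P,\tag{30}$$

$$|\Delta P|\le C\,R^3\beta^{-4}\max(1,\beta\mu)^6.\tag{31}$$

*The constants in (21) and (31) depend only on $q$, and on $z_*$ for bosons.*

### 5.3 Discussion

At fixed fugacity, (21) requires only that $R$ be small compared to the thermal wavelength $\lambda_T$. The error in $\beta\lambda_T^3P$ is then $O(R^3/\lambda_T^3)$. This power cannot be improved. For fermions with $q=1$ both corrections in (30) vanish, and for hard spheres the true correction is of order $R^3$ [10].

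For strongly degenerate fermions, put $T_F=k_F^2=\mu$. Then (21) and (31) become:

$$\frac T{T_F}\ge C\,(k_FR)^{1/2},\qquad|\Delta P|\le C\,k_F^5\,(k_FR)^3\Big(\frac{T_F}T\Big)^2.$$

For a fixed potential with $a>0$, the error is small compared to the Huang Yang scale $k_F^5(k_Fa)^2$ whenever $T/T_F\gg(k_FR)^{1/2}$. This range begins at the same power of the density at which that of [12] ends, and it includes hard spheres.

Formula (30) also shows what the generalized Beth Uhlenbeck formula leaves out. The traces over internal states make (7) a polynomial of degree two in $q$. The third finite difference in $q$ of the true pressure, however, is $192\pi^2a^2\rho^2\partial_\mu\rho+O(R^3)$. For at least one $q\in\{1,2,3,4\}$, the pressure given by (7) is thus wrong by at least $24\pi^2a^2\rho^2\partial_\mu\rho-O(R^3)$. For hard spheres, (30) reduces this error by a full power of $R/\lambda_T$.

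Our proof has three limitations. It uses $v\ge0$, so it says nothing about the bound states which (7) formally includes. It does not reach zero temperature. For bosons, the constants are not uniform as $z_*\to1$, so it does not reach the Bose Einstein transition.

## 6. Conclusion

Ursell operators separate collisions from exchange cycles. We have shown that, after time slicing and the subtraction (8), this separation leads to a convergent series for a repulsive Fermi gas of any degeneracy. Its first terms give the pressure with an explicit error bound.

Several ingredients come from earlier work. The summation of cycles into operator fractions is that of [2]. Tree bounds for Brownian loops go back to [7], and Wiener sausage estimates are used for hard cores in [8]; for bosons, convergence at $z<1$ is already contained in that work. Time slices which are long on the scale of a collision were used for bosons in [16]. The tree and determinant bounds are those of [14, 15]. The products of collision operators in (25) are the first terms of the binary collision expansion of Lee and Yang [6], who also obtained the second order coefficients formally. We claim no novelty for the values of these coefficients.

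The additional step is the inequality (9). It makes the loop expansion converge for the active segments when $z>1$, and leaves lines to which Gram's inequality applies. The expansions of [10, 13] for hard core fermions concern trial states and give one-sided bounds, whereas (14) represents the partition function itself.

## APPENDIX I: ESTIMATES ON BROWNIAN CHAINS

**Trees.** Let $n_R(\omega)$ be the least number of intervals in a partition of $[0,1]$ on each of which $\omega$ has diameter at most $R$. For a chain, put $\mathcal N(c)=\sum_{\omega\in c}[1+R^2n_R(\omega)]$.

Consider two segments and the common refinement of their partitions. On each interval, the relative translations which produce a contact lie in a ball of radius $3R$. For two chains of given shapes, each pair of segments falls in the same slice for exactly one relative shift of the slices. The relative placements which produce a contact therefore have measure at most

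$$CR^3\sum_{\omega\in c,\ \omega'\in c'}[n_R(\omega)+n_R(\omega')]\le CR\,\mathcal N(c)\mathcal N(c').\tag{32}$$

Divide each slice into *cells* of duration $\delta=1/\lceil R^{-2}\rceil$. Brownian motion stays within $R/4$ of its starting point during a time $R^2$ with a fixed positive probability. By the strong Markov property, the number of pieces of diameter $R/2$ needed in one cell has a geometric tail. Different cells are independent. For an open chain of length $\ell$ and small $b>0$, we thus have:

$$\mathbb E\,e^{b\mathcal N}\le e^{b\ell}(1+CbR^2)^{\ell/\delta}\le e^{Cb\ell}.$$

The same holds for the larger quantity $\mathcal N'$ defined with $n_{R/2}$.

A closed chain lifts to a bridge $\omega(u)+(u/\ell)(y-\omega(\ell))$, where $\omega$ is a Brownian motion starting at 0 and $y\in L\mathbb Z^3$. In infinite space $y=0$. Refining the partition to take account of the linear drift gives

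$$\mathcal N\le\mathcal N'(\omega)+\ell+2|y|+2|\omega(\ell)|.$$

The bridge has mass $e^{\ell\Delta}(y)$, and $\sum_ye^{\ell\Delta}(y)e^{2b|y|}\le Ce^{Cb^2\ell}$. By the Cauchy Schwarz inequality, the integral of $e^{b\mathcal N}$ is again at most $Ce^{Cb\ell}$.

Fix $b$ so small that $\vartheta e^{Cb}<1$. The integral of $\vartheta^\ell e^{b\mathcal N/2}\mathcal N^d$ over the lengths and shapes of one chain is then at most $C^dd!$ for $d\ge1$. We bound $N^6$ by $C\prod_ie^{b\mathcal N(c_i)/2}$, and apply (32) along each edge of a tree with degrees $d_i$. The result is at most $C^pR^{p-1}\prod d_i!$. Finally,

$$\sum_{\text{trees}}\prod_id_i!=(p-2)!\sum_{\sum d_i=2p-2}\ \prod_id_i\le C^pp!,$$

which proves (16).

**At most three encounters.** Take independent Brownian particles whose positions are distributed by Lebesgue measure. This measure is stationary. An *encounter* specifies a pair of particles and a cell during which they come within distance $R$. Suppose that $j\le3$ encounters connect a group of particles. Their graph is a tree, or has one cycle, or is a triple edge. In these three cases, the measure per unit volume is at most $CR^{3j}$ times, respectively:

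$$1,\qquad(\Delta t+\delta)^{-3/2},\qquad(t_2-t_1+\delta)^{-3/2}(t_3-t_2+\delta)^{-3/2}.\tag{33}$$

Here the $t_i$ are the ordered starting times of the cells, and $\Delta t$ is the time span of the encounters in the cycle.

To see this, condition on all increments inside the specified cells. Let $R\Theta$ be $R$ plus the sum of the diameters of the paths in these cells. Each moment of $\Theta$ is bounded uniformly in $R$. An encounter forces the relative position at the start of its cell to be at most $R\Theta$. The encounters of a spanning tree therefore confine the initial positions to a volume $C(R\Theta)^3$ per edge.

Adding the relative positions around a cycle eliminates the initial positions. After removing the increments inside the specified cells, we are left with a centered Gaussian vector which must have modulus at most $CR\Theta$. It is independent of $\Theta$, and its variance per component is at least $2(\Delta t-2\delta)$. The probability is thus at most $C(R\Theta)^3(\Delta t+\delta)^{-3/2}$; when $\Delta t\le4\delta$ this bound is trivial. For a triple edge, the two Gaussian vectors come from disjoint time intervals and are independent. Averaging over $\Theta$ gives (33).

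Now let each cell run over a prescribed slice. The sum is at most $CR^j$ times the time integral of (33) with $\delta=0$. This integral is bounded, uniformly in the slices, in each case that we need:

(i) For a tree it equals one.

(ii) For two encounters of the same pair in different slices, it is at most $\int_0^1\!\int_0^1(t+t')^{-3/2}dt\,dt'$.

(iii) For a triangle, or for the time ordered sequence $(12,23,12)$, integrating over the middle time gives a factor $\min(1,\Delta t)$. The remaining singularity $\Delta t^{-1/2}$ is integrable.

(iv) For three encounters of the same pair in different slices, it is at most $C\int_0^1[t(1-t)]^{-1/2}dt$.

Case (iii) gives the bound on $U_3''$ used in section 5.2.

**Proof of (17).** If $\tau>0$ and $E\ge j$, we can choose $j$ distinct contacts which connect the $p$ chains. There are at most $N^6$ choices, and each fixes all slices up to a common shift. Since $M\ge4$, some slice contains none of these contacts. We integrate over the paths in that slice, which turns each of them into a heat kernel.

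What remains of the chains is a collection of arcs, some possibly reduced to a point. Each arc visits a slice at most once, so it is a portion of one of the particles considered above. The chosen contacts join the arcs into groups, and two contacts between the same arcs lie in different slices. By (i) to (iv), the product of the measures per unit volume of the groups is at most $CR^j$.

The heat kernels connect the groups. We keep a spanning tree of kernels, each of which integrates to one, and bound the others by their supremum, which is less than one. Since $\tau\le3$, the sum over lengths converges and gives (17). For $j=1$ there is no cycle of encounters, and the argument applies unchanged in the box.

## APPENDIX II: THE IDEAL GAS LINES

It suffices to treat $G$, because of (13). For bosons, and for $|\zeta|<1/2$, the required bounds follow directly from the geometric series $G=\sum_{m\ge1}A^m$.

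For fermions with $\zeta=e^\mu$ and $\mu\le1/4$, we have:

$$G=\sum_{m=1}^M\mathsf S^mF_m(k^2-\mu),\qquad F_m(\epsilon)=\frac{e^{-m\epsilon}}{1+e^{-M\epsilon}}\le\min(1,e^{-\epsilon}).$$

This proves (c).

Write $F=F_m=e^{-\psi}$. Then $|\psi'|\le M$, $0\le\psi''\le M^2/4$ and $\int\psi''=M$. Hence $|F'|\le MF$ and $|F''|\le M^2F$. Since $F$ is log-concave and bounded by one, we also have $\int|F'|\le2$, and therefore $\int|F''|\le3M$.

Let $u(k)=kF(k^2-\mu)$ on the real line. Then $u'=F+2k^2F'$ and $u''=6kF'+4k^3F''$. In each square containing a derivative of $F$, we bound one such factor pointwise and integrate the other in $\epsilon$. This gives $\|u'\|_2^2\le CM$ and $\|u''\|_2^2\le CM^3$.

The $L^1(\mathbb R^3)$ norm of the radial kernel of $F$ is $C\int_0^\infty x|\hat u(x)|\,dx$. We apply the Cauchy Schwarz inequality on $x<M$ and on $x>M$, and find that this norm is at most

$$C\big(M^{1/2}\|u'\|_2+M^{-1/2}\|u''\|_2\big)\le CM.$$

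Summing over $m$ proves (a).

The eigenvalues of $\mathsf S$ are $e^{i\phi}$, where $\phi\in(-\pi,\pi]$ is an odd multiple of $\pi/M$. With $\epsilon=k^2-\mu$, the symbol of $G$ satisfies:

$$|\hat G(\phi,k)|=\frac{e^{-\epsilon}}{|1-e^{i\phi-\epsilon}|}\le\frac{Ce^{-k^2}}{|\phi|+\min(1,|\epsilon|)}\le Ce^{-k^2}|\phi|^{-1/2}\big(1+|\epsilon|^{-1/2}\big).$$

Thus $M^{-1}\sum_\phi\int|\hat G|\le C$. At fixed $M$, the symbol is continuous in $(\zeta,k)$ for $0\le\zeta\le e^{1/4}$ and has Gaussian decay. The same bound therefore holds for the momentum sums in a large box. We obtain (b) by taking for $\alpha$ and $\alpha'$ the plane waves multiplied by $|\hat G|^{1/2}$ and $\hat G|\hat G|^{-1/2}$.

Finally, replacing $\zeta$ by $\zeta(1+u)$ replaces $G$ by $(1+u)G(1-uG)^{-1}$. We choose $c_0$ in (3) so that $|u|$ times the bound in (a) is at most $1/2$. The geometric series then extends (a), and the bound on the symbol, to all of $\mathcal D$.

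## APPENDIX III: THE COLLISION MATRIX

Let $v$ be bounded, $R\le1$ and $h=-2\Delta+v$. The function (1) satisfies $h\varphi=v$, $0\le\varphi\le1$ and $\int v(1-\varphi)=8\pi a$. Put

$$\mathsf T_\lambda[F_1,F_2]=\langle F_1,vF_2\rangle-\langle vF_1,(h+\lambda)^{-1}vF_2\rangle,$$

so that $\mathsf T(\lambda;k',k)=\mathsf T_\lambda[e^{ik'\cdot x},e^{ik\cdot x}]$.

For $\lambda_0=|\lambda|>0$, completing the square gives:

$$\mathsf T_{\lambda_0}[F,F]=\min_w\int\big(v|F-w|^2+2|\nabla w|^2+\lambda_0|w|^2\big).\tag{34}$$

The minimizer is $w_F=(h+\lambda_0)^{-1}vF$. In the sector $|\arg\lambda|\le3\pi/4$, the operator $K=(h+\lambda_0)(h+\lambda)^{-1}$ has norm at most 3. The resolvent identity gives

$$(\mathsf T_\lambda-\mathsf T_{\lambda_0})[F_1,F_2]=(\lambda-\lambda_0)\langle w_{F_1},Kw_{F_2}\rangle.$$

Together with (34), this yields:

$$|\mathsf T_\lambda[F_1,F_2]|\le7\,\mathsf T_{\lambda_0}[F_1,F_1]^{1/2}\,\mathsf T_{\lambda_0}[F_2,F_2]^{1/2}.\tag{35}$$

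In (34), take for $w$ the product of $F$ with a smooth cutoff equal to one for $|x|\le R$ and to zero for $|x|\ge2R$. For $F=1$, $\sin k\cdot x$ and $\cos k\cdot x-1$, we get the upper bounds $C(1+\lambda_0)$ times $R$, $k^2R^3$ and $k^4R^5$ respectively. By parity, $\mathsf T_\lambda$ does not couple even and odd functions. So (35) shows that $\mathsf T(\lambda;k',k)-\mathsf T_\lambda[1,1]$ is bounded by the right side of (26).

It remains to calculate $\mathsf T_\lambda[1,1]$. Let $w=\varphi$ for $|x|\le R$, and $w=\varphi\,e^{-\kappa(|x|-R)}$ outside. Then

$$\varrho:=(h+\lambda)w-v=\lambda\varphi\,\mathbf 1(|x|\le R)+\frac{2\kappa a}R\,\delta(|x|-R).$$

We substitute $v=(h+\lambda)w-\varrho$ on both sides of the resolvent. With the bilinear pairing $(\cdot,\cdot)$, we get:

$$\mathsf T_\lambda[1,1]=\int v(1-w)+(w,\varrho)-\big(\varrho,(h+\lambda)^{-1}\varrho\big).$$

The first term equals $8\pi a$, and the second equals $8\pi a^2\kappa+O(|\lambda|R^3)$. Since $\|K\|\le3$ and $h\ge-2\Delta$, the third is bounded by a constant times the Coulomb energy of $|\varrho|$, that is by $C(|\lambda|^2R^5+|\lambda|R^3)$. This proves (26).
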